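# Semidefinite lifts of optimal size for smooth convex bodies and random polytopes in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** How large must a semidefinite program be to replace a large or infinite family of affine constraints on $d$ variables? We find the exact exponent in two basic cases, for every fixed $d\ge2$. A convex body with a $C^s$ boundary of positive curvature is approximated within $\varepsilon$ by a projected spectrahedron of size $\varepsilon^{-(d-1)/(4s)+o(1)}$, and some such bodies require this size. A random polytope with $v$ vertices has semidefinite extension complexity $v^{1/4+o(1)}$, where the known bounds were of order $v^{1/4}$ and $v^{1/2}$. As in kernel Sum-of-Squares schemes, inequalities become equalities with sums of squares at sample points. We use one feature map on all the patches of the boundary, and retrieve the data of each patch through an error-correcting code.

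**Keywords:** Sum-of-squares, positive semidefinite rank, extension complexity, convex bodies, random polytopes.

## 1 Introduction

Consider a convex problem with $d$ variables and a continuum of affine constraints,
$$\min_{x\in\mathbb R^d}\ \mathcal L(x)\quad\text{s.t.}\quad \ell_y(x):=\langle\nu(y),y-x\rangle\ge0,\quad\forall\,y\in\partial K,\tag{1}$$
where $K$ is a convex body and $\nu(y)$ is its outer unit normal at $y$. To solve (1) by semidefinite programming, one replaces $K$ by a *shadow of size $N$*: a linear image of an affine slice of the cone $S^N_+$ of $N\times N$ positive semidefinite matrices. Let $\operatorname{sxc}(Q)$ be the least size of such a representation of a set $Q$. With $\mathbb B$ the unit ball, put
$$\operatorname{sxc}_\varepsilon(K):=\min\{\operatorname{sxc}(Q):\ K\subset Q\subset K+\varepsilon\mathbb B\}.$$
We ask how $\operatorname{sxc}_\varepsilon(K)$ grows as $\varepsilon\to0$, and how $\operatorname{sxc}(P)$ grows with the number of vertices of a typical polytope $P$.

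One motivation for these questions is the kernel Sum-of-Squares (kSoS) scheme of Aubin-Frankowski and Rudi (2023), which builds on Rudi et al. (2020). It samples the constraints and turns each sampled inequality into an equality
$$\ell_y(x)=\langle\phi(y),A\phi(y)\rangle,\qquad A\succeq0,\tag{2}$$
for a feature map $\phi$. The remaining error is absorbed by a positive margin. When the constraints are indexed by a $D$-dimensional domain and have a smooth representation, $N$ samples give an error $O(N^{-s/D})$. Our lifts also involve equalities and a margin, but we adapt the features to $K$ and let them be matrix-valued. With $D=d-1$, this multiplies the exponent by four, and no semidefinite formulation does better in general.

**Theorem 1 (Informal main result).** *Fix $d\ge2$ and $s\ge2$. In the worst case over convex bodies $K$ with a $C^s$ boundary of positive curvature, and with high probability for a random polytope $P$ with $v$ vertices,*
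$$\operatorname{sxc}_\varepsilon(K)=\varepsilon^{-\frac{d-1}{4s}+o(1)},\qquad \operatorname{sxc}(P)=v^{\frac14+o(1)}.$$

Theorems 2 and 3 make this precise. Both upper bounds follow from Theorem 7, which assembles $n$ local kSoS representations into a global one of size $n^{1/4+o(1)}$.

**Comparison with previous work.** Polytopes with $O(\varepsilon^{-(d-1)/2})$ facets or vertices approximate any convex body (Dudley, 1974; Bronshtein and Ivanov, 1975), and the ball needs that many. Lifts can be much smaller (Ben-Tal and Nemirovski, 2001). Their approximation power for general bodies was studied by Barvinok and Veomett (2008) and Barvinok (2012), mainly as $d$ grows. Helton and Nie (2009) constructed exact lifts of positively curved semialgebraic bodies.

For polytopes, Gouveia et al. (2015) proved that $\operatorname{sxc}(P)\ge(dv)^{1/4}$ when $P$ is generic. Shitov (2014) gave linear lifts of size $O(v^{2/3})$ for all polygons. Kwan et al. (2022) showed that random polytopes have linear extension complexity $\Theta(v^{1/2})$. To our knowledge this was also the best published upper bound on their semidefinite extension complexity. We close the gap, and so obtain a quadratic separation between the two kinds of lifts for random polytopes in every dimension.

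Several of our ingredients come from earlier work. Sharing factors between well-separated patches, and charging the error to distant pairs, is the method of Kwan et al. (2022). Splitting an address into blocks is a classical device of circuit complexity, used for linear lifts by Hrubeš and Talebanfard (2023). Product codes are due to Elias (1954), and their local linear relaxation follows Feldman et al. (2005). The lower bound adapts the counting argument of Rothvoß (2013) and Briët et al. (2015). The main new step is Theorem 5, which stores $N^4$ numbers in a factorization of size $N^{1+o(1)}$ while using a margin of only $N^{o(1)}$.

**Limitations.** The dimension is fixed and the $o(1)$ terms decay slowly. Positive curvature is used in the proof, and we do not determine the exponent for arbitrary convex bodies or arbitrary polytopes. Our bounds concern the size of the matrix variable, not running time.

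Section 2 states the two applications. Section 3 proves the general factorization theorem, and Section 4 applies it. Auxiliary lemmas are collected in Section 5. The appendix, Section 6, proves the lower bound for smooth bodies.

## 2 Examples

**Notation.** We write $[n]=\{1,\dots,n\}$, $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $d_H$ for the Hamming distance. Implicit constants may depend on $d$, $s$ and $K$.

**Psd rank.** The psd rank $\operatorname{rk}(S)$ of a matrix $S$ is the least $N$ such that $S(u,x)=\operatorname{tr}(A_uB_x)$ for some $A_u,B_x\in S^N_+$. It is infinite if $S$ has a negative entry. We use the following rules without further comment.

- It does not increase under transposition, deletion or repetition of rows, or nonnegative scaling of rows.
- It is subadditive under sums and concatenation, by taking block-diagonal factors.
- It is at most $N$ if every row is a sum of squares of functions from one $N$-dimensional space, as in (2).

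The last rule applies when every row is a nonnegative combination of $N$ fixed nonnegative functions. In particular, it applies when $S\ge0$ depends on the column only through a label with $N$ values. On $\{0,1\}^k$ we have $\operatorname{rk}(d_H)\le2k$, because
$$d_H(\alpha,\beta)=\sum_{i\in[k]}\big(\alpha_i(1-\beta_i)+(1-\alpha_i)\beta_i\big).\tag{3}$$

We quote two facts.

**(F1)** Suppose a full-dimensional polytope $\operatorname{conv}\{x_j\}$ lies in a polytope $\{x:\ell_i(x)\ge0\ \forall i\}$. The least size of a shadow nested between them is $\operatorname{rk}[\ell_i(x_j)]$ (Gouveia et al., 2013; Gouveia et al., 2015, Section 3).

**(F2)** The vertex coordinates of a polytope $P$ generate a field of transcendence degree at most $\operatorname{sxc}(P)^4$ over $\mathbb Q$ (Gouveia et al., 2015, proof of Theorem 2.1).

### 2.1 Smooth convex bodies

**Theorem 2.** *Fix integers $d\ge2$ and $s\ge2$.*

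1. *Every convex body $K\subset\mathbb R^d$ with a $C^s$ boundary of positive Gaussian curvature satisfies $\operatorname{sxc}_\varepsilon(K)\le\varepsilon^{-(d-1)/(4s)-o(1)}$ as $\varepsilon\to0$.*
2. *There are such a body $K$ and a constant $C$ with $\operatorname{sxc}_\varepsilon(K)\ge\varepsilon^{-(d-1)/(4s)}/\log^C(1/\varepsilon)$ for all small $\varepsilon$.*

The exponent is thus $(d-1)/8$ for $C^2$ bodies and $0$ for $C^\infty$ bodies.

### 2.2 Random polytopes

**Theorem 3.** *Fix $d\ge2$. Let $P$ be the convex hull of $n$ independent uniform points on the unit sphere of $\mathbb R^d$, or in the unit ball, and let $v$ be its number of vertices. With probability tending to one, $\operatorname{sxc}(P)=v^{1/4+o(1)}$.*

Here the lift is exact. These are the two models considered by Kwan et al. (2022).

## 3 Theoretical results

Fix a convex body $K$ with a $C^2$ boundary of positive curvature. Let $M_0$ be the constant of Lemma 11, which depends only on $K$. For a scale $h\to0$ and an integer $R=h^{-o(1)}$, we consider sample points and constraints of the following form.

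**(A₁)** There are centres $y_\beta\in\partial K$ at mutual distance at least $h$, a finite set $\Xi$, and maps $x_\beta:\Xi\to\mathbb R^d$, called *patches*. They satisfy $|x_\beta(\xi)-y_\beta|\le2h$ and $\operatorname{dist}(x_\beta(\xi),\partial K)\le h^2$.

**(A₂)** The coordinates of all the patches lie in one space $\mathcal F\subset\mathbb R^\Xi$ of dimension at most $R$, which contains the constants.

**(A₃)** The constraints are finitely many functions $\ell(x)=\langle\nu(y_\ell),y_\ell-x\rangle+\tau_\ell$, with $y_\ell\in\partial K$ and $|\tau_\ell|\le h^2$.

**(A₄)** There is one feature map $\phi:\Xi\to\mathbb R^R$ with the following property. Whenever $|y_\ell-y_\beta|\le(M_0+2)h$, some $A\in S^R_+$ satisfies $\ell(x_\beta(\xi))=\langle\phi(\xi),A\phi(\xi)\rangle$ for all $\xi\in\Xi$.

**Remarks on the assumptions.** By (A₁) there are $O(h^{-(d-1)})$ patches. Assumption (A₄) asks for a kSoS representation only on patches close to the contact point of the constraint. On the other patches, curvature makes $\ell$ positive, and this provides the margin.

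**Roadmap of the results.** If all patches use the same features, a constraint sees on every patch the values that it takes on its own patch. The error is a combination of differences $f(\beta)-f(\alpha)$, where $f$ is a table of patch data. Lemma 4 represents such differences for tables with two indices. Theorem 5 treats four indices with a much smaller margin. Theorem 7 applies this on a bounded number of scales.

**Lemma 4 (kSoS representation of a difference).** *Let $N=2^m$. Suppose each row $\omega$ comes with a label $a_\omega\in\{0,1\}^m$ and with vectors $V_\omega(a)\in\mathbb R^p$, for $a\in\{0,1\}^m$, of norm at most $\kappa$.*

1. *For columns $(a,w)$ with $w\in\mathbb R^p$ and $|w|=1$,*
$$\operatorname{rk}\big[\langle V_\omega(a)-V_\omega(a_\omega),w\rangle+5\kappa\,d_H(a,a_\omega)\big]\le N+(m+1)p.$$
2. *Let $p=N$, index the coordinates by $b\in\{0,1\}^m$, and give each row a second label $b_\omega$. For columns $(a,b)$,*
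$$\operatorname{rk}\big[V_\omega(a)_b-V_\omega(a_\omega)_{b_\omega}+5\kappa\big(d_H(a,a_\omega)+d_H(b,b_\omega)\big)\big]\le(m+3)N.$$

*Proof.* By scaling, take $\kappa=1$. Fix $\omega$ and put $\delta=a-a_\omega\in\mathbb R^m$, so that $|\delta|^2=d_H(a,a_\omega)$. Define
$$F(a)=\big(V_\omega(a)-V_\omega(a_\omega)\big)\otimes\delta/|\delta|^2,\qquad F(a_\omega)=0.$$
The entry in 1) equals
$$\big|F(a)+\tfrac12\,w\otimes\delta\big|^2+\Big(\tfrac{19}4|\delta|^2-|F(a)|^2\Big).$$
Since $|F(a)|^2\le4|\delta|^2$, the last bracket is a nonnegative function of $a$. Both terms are therefore sums of squares of functions in the span of the $N$ indicators of the values of $a$, the $w_i$, and the products $w_ia_j$. This span does not depend on $\omega$.

For 2), take $w=e_b$ and add $V_\omega(a_\omega)_b-V_\omega(a_\omega)_{b_\omega}+5d_H(b,b_\omega)$. This matrix is nonnegative and depends on the column only through $b$. ∎

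For a table with entries in $[-1,1]$, Lemma 4 needs $\kappa=\sqrt N$. In high dimension this exceeds the margin that curvature provides. The next theorem removes this factor.

**Theorem 5 (Tables with a small margin).** *There are numbers $\Gamma_m=2^{o(m)}$, $\Gamma_m\ge1$, such that every $f:\{0,1\}^{4m}\to[-1,1]$ satisfies*
$$\operatorname{rk}\big[f(\beta)-f(\alpha)+\Gamma_m\,d_H(\alpha,\beta)\big]_{\alpha,\beta}\le\Gamma_m2^m.$$

*Proof.* Let $N=2^m$, which we may assume large. Call a matrix *small* if its psd rank is at most $N^{1+o(1)}$, uniformly in $f$. A sum of $O(m)$ small matrices is small. So is the Hamming distance on any subset of the bits, by (3).

Split the addresses into blocks of $m$ bits, $\alpha=(a,b,c,i)$ and $\beta=(a',b',c',i')$. Write $\bar\alpha=(a,b,c)$ and $\bar\beta=(a',b',c')$.

**Case of a table with values in $\{0,1\}$.** Encode the $N$ bits $f(\bar\alpha,\cdot)$ by the code of Lemma 8, obtaining $z(\bar\alpha)\in\{0,1\}^p$. Lemma 9 gives sign vectors $r(b)\in\{\pm1\}^p$ such that the unit vectors with coordinates
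$$w(a,b,c)_j=p^{-1/2}(-1)^{z(a,b,c)_j}\,r(b)_j$$
satisfy
$$\sum_b\langle u,w(a,b,c)\rangle^2\le100\,|u|^2\qquad\text{for all }a,c\text{ and }u\in\mathbb R^p.\tag{4}$$
Let $\rho_w$ be the fraction of coordinates in which $w(\bar\alpha)$ and $w(\bar\beta)$ differ. Define $\rho_z$ likewise for $z(\bar\alpha),z(\bar\beta)$, and $\rho_r$ for $r(b),r(b')$. Then
$$-2\rho_w=\langle w(\bar\alpha),\,w(a',b',c')-w(a',b',c)\rangle+\langle w(\bar\alpha),\,w(a',b',c)-w(a,b,c)\rangle .$$

To the first term apply Lemma 4-1) in transposed form. The row is $\omega=\beta$ with label $c'$, the vectors are $V_\beta(c)=-w(a',b',c)$, and the column is $(c,w(\bar\alpha))$. Here $\kappa=1$.

To the second term apply Lemma 4-2). The row is $\omega=\alpha$ with labels $(a,b)$, and $V_\alpha(a')_{b'}=\langle w(\bar\alpha),w(a',b',c)\rangle$. By (4) we may take $\kappa=10$. Adding the two results shows that $25\,d_H(\alpha,\beta)-\rho_w$ is small.

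Next, $\rho_w+\rho_r-\rho_z$ is an average over $j\in[p]$ of nonnegative matrices. Each depends on $\beta$ only through $(z(\bar\beta)_j,r(b')_j)$, so the average is small. The matrix $d_H(b,b')-\rho_r$ is nonnegative and depends on $\beta$ only through $b'$, so it is small too. Hence
$$26\,d_H(\alpha,\beta)-\rho_z\quad\text{is small.}\tag{5}$$

Finally,
$$f(\beta)-f(\alpha)=\big[f(\bar\beta,i')-f(\bar\beta,i)\big]+\big[f(\bar\beta,i)-f(\bar\alpha,i)\big].$$
The first bracket plus $d_H(i,i')$ is nonnegative and depends on $\alpha$ only through $i$. The second bracket plus $L\rho_z$ is small by Lemma 8, where $L=N^{o(1)}$. Together with (5), this shows that $f(\beta)-f(\alpha)+(26L+1)\,d_H(\alpha,\beta)$ is small.

**Case of a real table.** Write
$$\tfrac12(f+1)=\sum_{j\in[m]}2^{-j}f_j+N^{-1}f_*,$$
where each $f_j$ has values in $\{0,1\}$ and $f_*$ has values in $[0,1]$. The previous case covers the $f_j$. For the remainder,
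$$f_*(\beta)-f_*(\alpha)=\big[f_*(a',b',c',i')-f_*(a,b,c',i')\big]+\big[f_*(a,b,c',i')-f_*(a,b,c,i)\big].$$
Apply Lemma 4-2) with $\kappa=\sqrt N$, taking $\omega=\beta$ for the first bracket and $\omega=\alpha$ for the second. It shows that $f_*(\beta)-f_*(\alpha)+5\sqrt N\,d_H(\alpha,\beta)$ is small. The factor $N^{-1}$ makes this margin at most $5\,d_H$. Summing the $m+1$ matrices proves the theorem. ∎

**Corollary 6 (Exchange of labels).** *Let rows $\ell$ and columns $x$ carry labels $\alpha(\ell),\beta(x)\in\{0,1\}^{4m}$. Suppose $|u_e|\le\delta$, $|f_e|\le1$ and $|\psi_e|\le1$ for $e\in[J]$, and put*
$$W(\ell,x)=\sum_e u_e(\ell)f_e(\beta(x))\psi_e(x),\qquad \widetilde W(\ell,x)=\sum_e u_e(\ell)f_e(\alpha(\ell))\psi_e(x).$$
*If $\theta\ge J\delta\Gamma_m$, then $\operatorname{rk}\big(W-\widetilde W+\theta\,d_H(\alpha,\beta)\big)\le4J\Gamma_m2^m+8m$.*

*Proof.* Let $\Delta=f_e(\beta)-f_e(\alpha)$, $u=u_e/\delta$ and $\psi=\psi_e$. Then
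$$u\psi\Delta+\Gamma_md_H=\sum_{\sigma,\sigma'=\pm1}\frac{1+\sigma u}2\cdot\frac{1+\sigma'\psi}2\,\big(\sigma\sigma'\Delta+\Gamma_md_H\big).$$
Apply Theorem 5 to $\pm f_e$, multiply by $\delta$ and sum over $e$. The unused multiple of $d_H$ has psd rank at most $8m$. ∎

**Theorem 7 (Main result).** *Under (A₁)–(A₄), the matrix $S=[\ell(x_\beta(\xi))]$, with rows $\ell$ and columns $(\beta,\xi)$, is nonnegative and satisfies*
$$\operatorname{rk}(S)\le h^{-\frac{d-1}4-o(1)}.$$

**Discussion of the result.** The bound does not depend on the number of constraints or on $|\Xi|$, and the factorization is exact. Smoothness beyond $C^2$ matters only in the applications, where it allows a larger $h$ for a given accuracy.

*Proof.* Fix an integer $T\ge1$ and let $h$ be small. Put $h_t=h^{t/T}$ for $0\le t\le T$. Choose $m\ge1$ such that $2^{4m}$ is at least the number of patches and $2^m=O(h^{-(d-1)/4})$. Set
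$$\kappa=C_1(m+R)\Gamma_m,\qquad M=C_2\sqrt{m\kappa},$$
where $C_1$ and $C_2$ are large constants depending only on $K$. Both $\kappa$ and $M$ are $h^{-o(1)}$, and $M>2M_0$.

**Clusters.** For each $t\in[T]$, tile $\mathbb R^d$ by a grid of cubes of diameter $h_t/2$. Colour each patch by the integer coordinates of the $T$ cubes containing its centre, reduced modulo $\lceil2\sqrt d(M+4)\rceil+1$. There are $O(M)^{dT}=h^{-o(1)}$ colours, so it suffices to treat the columns of one colour.

A *cluster of level $t$* is the union of the patches of this colour whose centres share a cube of the $t$-th grid. Its diameter is at most $5h_t$, and distinct clusters of level $t$ are at distance at least $Mh_t$. The whole colour class is the only cluster of level $0$.

By this separation, each cluster of level $t+1$ lies in one cluster of level $t$, and we call it a *child* of that cluster. A cluster has at most $k=O(h^{-d/T})$ children. The clusters of level $T$ are single patches. At each level, label the clusters by distinct elements of $\{0,1\}^{4m}$.

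For $t\ge1$, say that $\ell$ is *attached* to a cluster $\alpha$ of level $t$ if $\operatorname{dist}(y_\ell,\alpha)\le M_0h_t$. Every $\ell$ is attached to the cluster of level $0$. A constraint is attached to at most one cluster per level. If it is attached to a child, it is attached to the parent.

**A telescoping sum.** Apply Lemma 10 to the vectors $(1,x)$ with $x$ in a cluster $\beta$ of level $t$. We obtain points $x_{\beta,0},\dots,x_{\beta,d}\in\beta$ and functions $\lambda^t_r$, affine on $\beta$, such that
$$x=\sum_{r=0}^d\lambda_r^t(x)\,x_{\beta,r},\qquad\sum_{r=0}^d\lambda^t_r(x)=1,\qquad|\lambda^t_r(x)|\le1\qquad(x\in\beta).$$
If $\beta$ does not span $\mathbb R^d$ affinely, the extra $\lambda_r^t$ are zero.

Let $\ell$ be attached to $\alpha$ at level $t$, and let $x$ lie in any cluster $\beta$ of that level. Define
$$D_t(\ell,x)=\sum_r\ell(x_{\alpha,r})\,\lambda^t_r(x),\qquad E_t(\ell,x)=D_t(\ell,x)+\kappa h_t^2\,d_H(\alpha,\beta).$$
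If $\ell$ is not attached at level $t$, set both rows to zero. When $\alpha=\beta$ we have $D_t=E_t=\ell(x)$. Lemma 11-1) gives
$$|\ell(x_{\alpha,r})|=O(h_t^2),\qquad|E_t|=O(m\kappa h_t^2).\tag{6}$$
Since $E_0=S$,
$$S=\sum_{t=0}^{T-1}(E_t-E_{t+1})+E_T.\tag{7}$$
We bound the psd rank of each term. In the term of index $t$, only the rows attached at level $t$ are nonzero.

**Case of $t<T$.** Put $W=D_t-E_{t+1}$, so that $E_t-E_{t+1}=W+\kappa h_t^2\,d_H(\alpha,\beta)$. For small $h$ we have $\kappa h_{t+1}^2\le h_t^2$. By (3) and (6), we can therefore write
$$W(\ell,x)=\sum_e u_e(\ell)\,v_e(x)$$
with $O(m)$ terms, $|u_e|=O(h_t^2)$ and $|v_e|\le1$. Each $v_e$ is some $\lambda^t_r$, some $\lambda^{t+1}_r$, a bit of the label at level $t+1$, or the complement of such a bit. So $v_e$ is affine on each cluster of level $t+1$.

List the children of each $\beta$ as $\beta1,\dots,\beta k$, with repetitions if necessary. Assign to each column $x\in\beta$ one index $j$ with $x\in\beta j$. Restrict to the columns with a given index $j$. There
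$$W(\ell,x)=\sum_{e,r}u_e(\ell)\,v_e(x_{\beta j,r})\,\lambda_r^{t+1}(x).$$
This has the form required by Corollary 6, with $J=O(m)$, $\delta=O(h_t^2)$ and the tables $\beta\mapsto v_e(x_{\beta j,r})$. For $C_1$ large, $W-\widetilde W+\kappa h_t^2d_H$ has psd rank $O(m\Gamma_m2^m)$, where
$$\widetilde W(\ell,x)=\sum_rw_r\,\lambda_r^{t+1}(x),\qquad w_r=W(\ell,x_{\alpha j,r})=\ell(x_{\alpha j,r})-E_{t+1}(\ell,x_{\alpha j,r}).$$

It remains to factor $\widetilde W$. If $\ell$ is attached to $\alpha j$, all the $w_r$ vanish. Otherwise put $\bar w=\ell(x_{\alpha j,0})$. Lemma 11-2) with $\rho=h_{t+1}$ gives $\bar w>0$ and
$$|\ell(x_{\alpha j,r})-\bar w|\le\frac{\bar w}{2d+2}.$$
The same bound holds for $|E_{t+1}(\ell,x_{\alpha j,r})|$. Indeed, this entry is zero unless $\ell$ is attached to another cluster of level $t+1$. In that case $|x_{\alpha j,0}-y_\ell|\ge Mh_{t+1}/2$, so $\bar w\ge c_0M^2h_{t+1}^2/4$, and the bound follows from (6) for $C_2$ large.

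Thus $|w_r-\bar w|\le\bar w/(d+1)$, and
$$\widetilde W(\ell,x)=\sum_{r=0}^d\Big(\frac{\bar w}{d+1}+(w_r-\bar w)\,\lambda_r^{t+1}(x)\Big)$$
is a nonnegative combination of the $2d+2$ nonnegative functions $1\pm\lambda_r^{t+1}$. Summing over $j$ gives
$$\operatorname{rk}(E_t-E_{t+1})=O(k\,m\,\Gamma_m2^m).$$

**Case of $t=T$.** Apply Lemma 10 to the evaluation functionals on $\mathcal F$. This gives at most $R$ points $\xi_e\in\Xi$ and functions $\psi_e$ with $|\psi_e|\le1$, such that $g=\sum_eg(\xi_e)\psi_e$ for every $g\in\mathcal F$. By (A₂), $\lambda_r^T\circ x_\beta\in\mathcal F$. Hence
$$D_T(\ell,x_\beta(\xi))=\sum_{e,r}\ell(x_{\alpha,r})\,\lambda^T_r(x_\beta(\xi_e))\,\psi_e(\xi).$$
Apply Corollary 6 with $W=D_T$, $J\le(d+1)R$ and $\delta=O(h^2)$. Replacing $\beta$ by $\alpha$ yields
$$\widetilde W(\ell,x_\beta(\xi))=\ell(x_\alpha(\xi))=\langle\phi(\xi),A_\ell\,\phi(\xi)\rangle$$
with $A_\ell\succeq0$. This is (A₄), which applies because $\ell$ is attached to the patch $\alpha$. Therefore $\operatorname{rk}(E_T)=O(R\,\Gamma_m2^m)$.

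Summing (7) and then summing over the colours, we get $\operatorname{rk}(S)\le h^{-(d-1)/4-d/T-o(1)}$. Since $T$ is arbitrary, the theorem follows. ∎

## 4 Application to the two examples

**Proof of Theorem 2-1).** Take a maximal $h$-separated set of centres $y_\beta\in\partial K$. Near $y_\beta$, the boundary is the graph
$$v\mapsto y_\beta+U_\beta v-g_\beta(v)\,\nu(y_\beta),$$
where $U_\beta$ is a linear isometry from $\mathbb R^{d-1}$ onto $\nu(y_\beta)^\perp$. We have $g_\beta(0)=0$, $\nabla g_\beta(0)=0$ and $\nabla^2g_\beta(0)\succeq cI$ for a constant $c>0$. By compactness, the $g_\beta$ are defined on a common ball, where their derivatives up to order $s$ are uniformly bounded and equicontinuous.

Let $\hat g_\beta$ be the Taylor polynomial of degree $s$ of $g_\beta$ at $0$, and put
$$x_\beta(\xi)=y_\beta+hU_\beta\xi-\hat g_\beta(h\xi)\,\nu(y_\beta).$$
For $\xi$ in any fixed ball, this point is within $o(h^s)$ of the corresponding point of $\partial K$, uniformly in $\beta$.

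Let $\Xi$ be a finite $h^s$-net of the unit ball of $\mathbb R^{d-1}$. As constraints take $\ell=\ell_y+h^s$, with $y$ in a finite $h^s$-net of $\partial K$. For small $h$, (A₁)–(A₃) hold, with $\mathcal F$ the polynomials of degree at most $s$.

To check (A₄), let $|y-y_\beta|\le(M_0+2)h$ and consider the polynomial
$$G(\xi)=h^{-2}\ell(x_\beta(\xi))=G(0)-h^{-1}\langle\nu(y),U_\beta\xi\rangle+\langle\nu(y),\nu(y_\beta)\rangle\,h^{-2}\hat g_\beta(h\xi).$$
Its linear coefficients are $O(1)$, since $|\nu(y)-\nu(y_\beta)|=O(h)$. Its quadratic part is at least $c|\xi|^2/4$, and its higher coefficients are $O(h)$. For a large constant $\rho$ and small $h$, we thus have $G>G(0)$ on the sphere $|\xi|=\rho$.

So $G$ attains its minimum over the ball $|\xi|\le\rho$ at an interior point $\xi_*$. Moreover $G(\xi_*)\ge0$, because the margin $h^s$ exceeds the Taylor error on this ball. Taylor's formula with integral remainder gives
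$$G(\xi)=G(\xi_*)+(\xi-\xi_*)^\top H(\xi)(\xi-\xi_*),\qquad H(\xi)=H_0+\sum_{1\le|\gamma|\le s-2}\xi^\gamma H_\gamma,$$
where $\gamma$ is a multi-index, the matrices are symmetric, $H_0\succeq cI/5$ and $\|H_\gamma\|=O(h)$. Now
$$H(\xi)=\Big(H_0-\sum_\gamma\|H_\gamma\|I\Big)+\sum_\gamma\sum_\pm\frac{1\pm\xi^\gamma}2\,\big(\|H_\gamma\|I\pm H_\gamma\big).$$
For small $h$, all the matrices in parentheses are positive semidefinite. Hence (A₄) holds with $R=O(1)$. The features are $1,\xi_1,\dots,\xi_{d-1}$ and their products with the functions $\sqrt{1\pm\xi^\gamma}$.

By Theorem 7 and (F1), a shadow $Q$ of size at most $h^{-(d-1)/4-o(1)}$ is nested between the convex hull $P$ of the samples and the set $P'$ cut out by the constraints.

To compare these sets with $K$, place the origin inside $K$. Every boundary point is within $O(h^s)$ of a sample, so $P\supset(1-O(h^s))K$. Conversely, let $tq\in P'$ with $q\in\partial K$ and $t>0$. Take $y$ in the net with $|y-q|\le h^s$. Then
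$$t\big(\langle\nu(y),y\rangle-h^s\big)\le\langle\nu(y),y\rangle+h^s,$$
so $P'\subset(1+O(h^s))K$. A dilate of $Q$ is therefore nested between $K$ and $K+O(h^s)\mathbb B$. Take $h$ to be a small multiple of $\varepsilon^{1/s}$. ∎

**Proof of Theorem 3.** Take $K=\mathbb B$ and a large constant $C$. Let $h=(C\log n/n)^{1/(d-1)}$ for the sphere, and $h=(C\log n/n)^{1/(d+1)}$ for the ball. Fix a maximal $h$-separated set of centres on the sphere. Two events have probability tending to one.

First, every cap $\{x\in\mathbb B:\langle u,x\rangle\ge1-h^2\}$ with $|u|=1$ contains one of the $n$ points. Indeed, it contains a cap of height $h^2/16$ whose direction lies in a fixed $(h/4)$-net of size $O(h^{-(d-1)})$. Each of these smaller caps has probability of order $C\log n/n$, and a union bound applies.

Second, for each centre, only $O(\log n)$ points lie both within $2h$ of it and within $h^2$ of the sphere. This follows from Chernoff's inequality and a union bound.

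On these events $(1-h^2)\mathbb B\subset P\subset\mathbb B$. So the facet inequalities of $P$ satisfy (A₃), and its vertices lie within $h^2$ of the sphere. Assign each vertex to a centre within $2h$ of it, and discard unused centres. List the vertices of each centre, with repetitions, by $\Xi=[R]$, where $R=O(\log n)$.

Then (A₁) and (A₂) hold with $\mathcal F=\mathbb R^\Xi$. Assumption (A₄) holds with $\phi(\xi)=e_\xi$ and a diagonal matrix $A$. By Theorem 7 and (F1),
$$\operatorname{sxc}(P)\le h^{-(d-1)/4-o(1)}.$$
There are $\Omega(h^{-(d-1)})$ disjoint caps of height $h^2$, and each contains a vertex. Hence $\operatorname{sxc}(P)\le v^{1/4+o(1)}$.

Almost surely, the first $d-1$ coordinates of all the $n$ points are algebraically independent over $\mathbb Q$. So (F2) gives $\operatorname{sxc}(P)\ge((d-1)v)^{1/4}$. ∎

## 5 Technical results on codes, bases and curvature

**Lemma 8 (A code with a short distance certificate).** *For large $N$ there are $p=N^{1+o(1)}$ with $p\ge N$, a number $L=N^{o(1)}$, and a map $z:\{0,1\}^N\to\{0,1\}^p$ with the following property. The matrix*
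$$u'_i-u_i+\frac Lp\,d_H\big(z(u),z(u')\big),$$
*with rows $(u,i)\in\{0,1\}^N\times[N]$ and columns $u'\in\{0,1\}^N$, has psd rank at most $N^{1+o(1)}$.*

*Proof.* Let $k=\lceil\sqrt{\log N}\rceil$, $t=\lceil\log N/\log k\rceil$, $p=(2k)^t$ and $L=10^t$. Since $t=o(\log N)$, we have $N\le p\le2^tkN=N^{1+o(1)}$ and $L=N^{o(1)}$.

The binary entropy of $1/10$ is less than $1/2$. By the Gilbert–Varshamov bound, for large $k$ there is a binary linear code $\mathcal C$ of length $2k$, dimension $k$ and minimum distance at least $2k/10$. Permute its coordinates so that the first $k$ carry the message.

Pad $u$ with zeros to an array indexed by $[k]^t$, and encode along each axis in turn. This gives an array $z=z(u)$ indexed by $[2k]^t$ that extends $u$. By linearity, its restriction to every axis-parallel line belongs to $\mathcal C$.

Fix the row $(u,i)$ and view $i$ as a position in the array. Let $z'=z(u')$, and let $e$ be the indicator of the positions where $z$ and $z'$ differ. For every axis-parallel line $\Lambda$ and every $q\in\Lambda$, the minimum distance of $\mathcal C$ gives
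$$10\operatorname{mean}_\Lambda(e)-e_q\ge0.\tag{8}$$

Let $\mu_j$ be the mean of $e$ over the positions that agree with $i$ in coordinates $j+1,\dots,t$. Then $\mu_0=e_i$ and $\mu_t=d_H(z,z')/p$. Each $10\mu_j-\mu_{j-1}$ is an average of expressions (8), over lines in direction $j$. Our entry equals
$$(z'_i-z_i+e_i)+\sum_{j\in[t]}10^{j-1}(10\mu_j-\mu_{j-1}).$$
It is thus a sum of nonnegative functions of $z'$, each depending only on the restriction of $z'$ to one line. So it is a nonnegative combination of the indicators of the events $z'|_\Lambda=w$, with $w\in\mathcal C$. There are at most $tp2^k=N^{1+o(1)}$ of these. ∎

**Lemma 9 (Random signs).** *Let $p\ge N$, and let $z(a,b,c)\in\{0,1\}^p$ be arbitrary, where each of $a,b,c$ takes $N$ values. There are vectors $r(b)\in\{\pm1\}^p$ for which (4) holds.*

*Proof.* Choose all the signs independently and uniformly. For fixed $(a,c)$, the $N\times p$ matrix $Z=[(-1)^{z(a,b,c)_j}r(b)_j]_{b,j}$ has independent uniform signs.

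Take $\frac14$-nets of the unit spheres of $\mathbb R^N$ and $\mathbb R^p$, of sizes at most $9^N$ and $9^p$. Then $\|Z\|\le2\max v^\top Zu$, the maximum being over the nets. By Hoeffding's inequality, $v^\top Zu>5\sqrt p$ has probability at most $e^{-25p/2}$. Since $N^281^pe^{-25p/2}<1$, some choice of signs gives $\|Z\|\le10\sqrt p$ for all $(a,c)$. This is (4). ∎

**Lemma 10 (Bases of maximal volume).** *A finite set of vectors contains a basis of its span in which every vector of the set has coordinates in $[-1,1]$.*

*Proof.* Choose the basis that maximizes the absolute value of the determinant, and apply Cramer's rule. ∎

**Lemma 11 (Growth of the constraints).** *There are $c_0,C_0,M_0>0$, depending only on $K$, with the following property. Let $h\le\rho\le1$ and let $\ell$ satisfy (A₃). Let $x,x'$ be within $h^2$ of $\partial K$, with $|x-x'|\le5\rho$.*

1. *We have $|\ell(x)|\le C_0(|x-y_\ell|^2+h^2)$.*
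2. *If $|x-y_\ell|\ge M_0\rho$, then $\ell(x)\ge c_0|x-y_\ell|^2$ and $|\ell(x')-\ell(x)|\le\ell(x)/(2d+2)$.*

*Proof.* The normal $\nu$ is Lipschitz. For $y,q\in\partial K$, the quantity $\langle\nu(y),y-q\rangle$ lies between two positive constant multiples of $|y-q|^2$. For close pairs this follows from Taylor's formula and positive curvature. For the other pairs it follows from strict convexity and compactness.

Write $y=y_\ell$, and take $q,q'\in\partial K$ within $h^2$ of $x,x'$. Then $\ell(x)=\langle\nu(y),y-q\rangle+O(h^2)$. This gives 1), and also the first claim of 2) for all large $M_0$, with $c_0$ independent of $M_0$. Moreover
$$\ell(x')-\ell(x)=\langle\nu(y)-\nu(q),q-q'\rangle+\langle\nu(q),q-q'\rangle+O(h^2)=O\big(\rho|x-y|+\rho^2\big).$$
Under the hypothesis of 2), this is $O(|x-y|^2/M_0)$. Taking $M_0$ large gives the last claim. ∎

## 6 Appendix: A body that needs large lifts

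We prove Theorem 2-2).

**Construction.** Let $\chi:\mathbb R^d\to[0,1]$ be smooth and supported in $\mathbb B$, with $\chi(0)=1$. On the unit sphere, choose pairwise disjoint caps, the $k$-th having radius of order $k^{-2}$. For each $k\ge k_0$, place in the $k$-th cap $n_k=\Theta((2^k/k^2)^{d-1})$ points $u_{k,i}$, so that all the balls $u_{k,i}+2^{-k}\mathbb B$ are disjoint.

Put $a_k=2^{-sk}/k$. Given patterns $\sigma_k\in\{0,1\}^{n_k}$, let $K$ be the body with radial function
$$u\mapsto1+\sum_{k\ge k_0}\sum_{i\in[n_k]}\sigma_{k,i}\,a_k\,\chi\big(2^k(u-u_{k,i})\big).$$
The supports are disjoint and the $k$-th inner sum has $C^s$ norm $O(1/k)$. So the series converges in $C^s$, with norm $O(1/k_0)$. For $k_0$ large, $K$ is convex with a $C^s$ boundary of positive curvature, whatever the patterns.

Fix $k$ and drop it from the notation. Put
$$x_j=(1+a)u_j,\qquad\ell_i(x)=1+\tfrac a2-\langle u_i,x\rangle,\qquad S_\sigma=[\ell_i(x_j)]_{\sigma_i=0,\ \sigma_j=1}.$$
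If $\sigma_j=1$, then $x_j\in K$. If $\sigma_i=0$, then $\partial K$ agrees with the unit sphere near $u_i$, so $\ell_i\ge0$ on $K+\frac a2\mathbb B$. Add the vertices of a simplex inside $K$ and the inequalities of a large box. Then (F1) gives
$$\operatorname{sxc}_{a/2}(K)\ge\operatorname{rk}(S_\sigma).\tag{9}$$
The matrix $S_\sigma$ does not depend on the patterns at the other scales.

**Counting.** Suppose $\sigma$ is not constant and $\operatorname{rk}(S_\sigma)\le N\le n$, with factors $A_i,B_j$. We show that $\sigma$ can be described by $O(N^4k)$ bits.

Restrict to the range of $\sum_jB_j$ and apply a congruence, so that $\sum_jB_j=I$. Then $0\preceq B_j\preceq I$ and $\operatorname{tr}A_i=\sum_j\ell_i(x_j)\le3n$. Apply Lemma 10 to the pairs $(A_i,\ell_i)$ with $\sigma_i=0$. It selects a set $\mathcal I$ of at most $J=N^2+d+1$ indices.

Let $\eta=a/(5J)$. For $i\in\mathcal I$, round the entries of $A_i$ to multiples of $\eta/N^2$, obtaining $\hat A_i$. Then $|\operatorname{tr}((\hat A_i-A_i)B)|\le\eta$ whenever $0\preceq B\preceq I$. We claim that $\sigma_j=1$ if and only if some $B$ with $0\preceq B\preceq I$ satisfies
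$$|\operatorname{tr}(\hat A_iB)-\ell_i(x_j)|\le\eta\qquad\text{for all }i\in\mathcal I.\tag{10}$$

If $\sigma_j=1$, take $B=B_j$. Now suppose that $\sigma_j=0$ and that $B$ satisfies (10). The pair $(A_j,\ell_j)$ is a combination of the selected pairs with coefficients in $[-1,1]$, so
$$|\operatorname{tr}(A_jB)-\ell_j(x_j)|\le2J\eta<a/2.$$
This is impossible, since $\operatorname{tr}(A_jB)\ge0$ and $\ell_j(x_j)=-a/2$.

Thus $\mathcal I$ and the matrices $\hat A_i$ determine $\sigma$. They take $O(N^4\log(n/a))=O(N^4k)$ bits.

**Conclusion.** There are $2^{n_k}-2$ nonconstant patterns. So for a constant $c>0$ and each large $k$, we can choose $\sigma_k$ with $\operatorname{rk}(S_{\sigma_k})\ge c\,(n_k/k)^{1/4}$. These choices define one body $K$.

Given a small $\varepsilon$, let $k$ be the largest index with $a_k\ge2\varepsilon$. Then $k=O(\log(1/\varepsilon))$ and $2^k=\Omega((k\varepsilon)^{-1/s})$. By (9),
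$$\operatorname{sxc}_\varepsilon(K)\ge c\,(n_k/k)^{1/4}\ge\varepsilon^{-\frac{d-1}{4s}}/\log^C(1/\varepsilon)$$
for a suitable constant $C$. ∎
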